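\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\sur}{sur}

\title{The universality threshold for spanning degenerate graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all fixed $d\geq 2$ and $\Delta$, we prove that $G(n,Cn^{-1/d})$ with high probability contains every $d$-degenerate graph on $n$ vertices with maximum degree at most $\Delta$, where $C=C(d,\Delta)$. When $\Delta\geq 2d$, this is optimal up to the value of $C$. It improves the bound $n^{-1/d+\varepsilon}$ of Campos, Morris, Morris, and Riordan. The result extends to all bounded degree graphs of 2-density at most $d$.
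\end{abstract}

\maketitle

\section{Introduction}

A graph is called {\it universal} for a family $\mathcal H$ if it contains a copy of every member of $\mathcal H$. The {\it universality threshold} of a family of $n$-vertex graphs is the value of $p$ at which the binomial random graph $G(n,p)$ is universal for it with probability $1/2$. This threshold is at least the threshold for containing any one member, and it is natural to ask when the two have the same order.

Universality of random graphs for bounded degree families has been studied since the work of Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski, and Szemer\'edi~\cite{ACKRRS}. Thresholds for individual spanning graphs are now much better understood~\cite{FKNP,KNP,PP}, but a union bound does not turn them into universality results. Indeed, the families in question have $n^{\Theta(n)}$ members, whereas a vertex is isolated with probability about $e^{-np}$. In this paper we find the order of the universality threshold for graphs of bounded degree and given degeneracy. For every integer $d\geq 2$ and every degree bound $\Delta\geq 2d$, we show that this threshold is $\Theta(n^{-1/d})$ both for
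\begin{itemize}
\item the family of spanning $d$-degenerate graphs, and
\item the larger family of spanning graphs with 2-density at most $d$.
\end{itemize}

\subsection{Degenerate graphs.}
A graph is {\it $d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbours. Let $\cD(n,d,\Delta)$ be the family of $d$-degenerate graphs on $n$ vertices with maximum degree at most $\Delta$. If $\Delta\geq 2d$, then it contains the $d$-th power of a path. The expected number of copies of this graph is at most $n!\,p^{dn-O(1)}$, so the universality threshold is at least $n^{-1/d}$ for large $n$.

For $d=1$, Montgomery~\cite{Montgomery} proved that the universality threshold has order $\ln n/n$. For $d\geq 2$, no logarithm is needed to embed a {\it single} member of $\cD(n,d,\Delta)$: its threshold is $O(n^{-1/d})$. This was shown by Riordan~\cite{Riordan} for $d\geq 3$, by Kahn, Narayanan, and Park~\cite{KNP} for the square of a path, and by Chen, Han, and Luo~\cite{CHL} in general.

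For universality, Nenadov~\cite{Nenadov} came within a polylogarithmic factor of $n^{-1/d}$ in the almost spanning case. In the spanning case, Ferber and Nenadov~\cite{FN} proved the bound $n^{-1/(2d)+o(1)}$. The correct exponent was found only recently, in answer to their question.

\begin{theorem}[Campos, Morris, Morris, Riordan~\cite{CMMR}]
\label{th:CMMR}
Let $\Delta\geq d\geq 1$ and $\varepsilon>0$ be fixed. If $p\geq n^{-1/d+\varepsilon}$, then whp\footnote{An event holds whp if its probability is $1-o(1)$ as $n\to\infty$.} $G(n,p)$ is universal for $\cD(n,d,\Delta)$.
\end{theorem}

This leaves the order of the threshold open. We remove the factor $n^{\varepsilon}$ altogether.

\begin{theorem}
\label{th:degenerate}
For all integers $d,\Delta\geq 2$ there is $C>0$ such that, if $p\geq Cn^{-1/d}$, then whp $G(n,p)$ is universal for $\cD(n,d,\Delta)$. Hence, for $\Delta\geq 2d$, the universality threshold of $\cD(n,d,\Delta)$ is $\Theta(n^{-1/d})$.
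\end{theorem}

\subsection{Bounded 2-density.}
The {\it 2-density} $m_2(H)$ is the maximum of $\frac{|E(F)|-1}{|V(F)|-2}$ over subgraphs $F\subset H$ with at least three vertices. In~\cite{CMMR}, Theorem~\ref{th:CMMR} is derived from the same bound for all bounded degree graphs with $m_2(H)\leq d$, where $d\geq 1$ may be any real number. Our result has this generality when $d\geq 2$ is an integer.

\begin{theorem}
\label{th:main}
For all integers $d,\Delta\geq 2$ there is $C>0$ such that, if $p\geq Cn^{-1/d}$, then whp $G(n,p)$ contains every $n$-vertex graph $H$ with maximum degree at most $\Delta$ and $m_2(H)\leq d$.
\end{theorem}

A $d$-degenerate graph on $v\geq 2$ vertices has at most $1+d(v-2)$ edges, so Theorem~\ref{th:main} implies Theorem~\ref{th:degenerate}. With $d=3$ it also covers planar graphs. Both theorems fail for $d=1$, because of isolated vertices.

\subsection{Exponentially small failure probability.}
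Let $\cF$ be a family of graphs on $[n]:=\{1,\ldots,n\}$. A {\it cover} of $\cF$ is a family $\cC$ of non-empty graphs such that every member of $\cF$ contains a member of $\cC$. The theorem of Park and Pham~\cite{PP} says that if $\cF$ has no cover of small weight, then a random graph is likely to contain a member of $\cF$. This comes at the price of a logarithmic factor in the edge probability.

Campos and Cheng~\cite{CC} proved a version with exponentially small failure probability, which is the main tool in~\cite{CMMR}. Following a question of Campos and Samotij~\cite{CS}, they also conjectured an optimal form of it; see~\cite{CSC} for subsequent work on this conjecture. However, any such statement for arbitrary families must lose a logarithm. We show that, for bounded degree graphs, the loss can be charged to connected components instead of edges. Let $|T|$ be the number of edges of $T$, let $c(T)$ be the number of its components that have an edge, and set
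$$
w_{q,\lambda}(T):=q^{|T|}\lambda^{c(T)},\qquad w_{q,\lambda}(\cC):=\sum_{T\in\cC}w_{q,\lambda}(T).
$$

\begin{theorem}
\label{th:fragmentation}
For all $\Delta\geq 2$ and $\eta\in(0,1)$ there is $C>0$ such that the following holds for large $n$. Let $0<q\leq n^{-\eta}$, let $L\geq 1$, and let $\cF$ be a family of graphs on $[n]$ with maximum degree at most $\Delta$. If $w_{q,n^{-\eta}}(\cC)>Ln^{\eta}$ for every cover $\cC$ of $\cF$, then $G(n,Cq)$ contains a member of $\cF$ with probability greater than $1-e^{-L}$.
\end{theorem}

\subsection{Proof strategy.}
The outline of the {\it proof of Theorem~\ref{th:main}} is that of Campos, Morris, Morris, and Riordan~\cite{CMMR}. We expose a random graph $G_0$ and show that, for every $H$, the family of graphs $H'\setminus G_0$ with $H'\cong H$ has no light cover. Given a light family $\cC$, we use $G_0$ to embed small parts of $H$ over the vertices where $\cC$ is concentrated, and then embed the rest by the local lemma. Theorem~\ref{th:fragmentation} then allows a union bound over $H$ in a second random graph. Two parts of this scheme need new arguments when $p=O(n^{-1/d})$.

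The first is {\it Theorem~\ref{th:fragmentation}}. We use the fragmentation method~\cite{ALWZ,FKNP}, with the minimal fragments of~\cite{PP}. As in~\cite{KNP}, a gain for every component makes a bounded number of rounds sufficient. As in~\cite{CC}, we condition on failure. Fragments that the conditioning does not make much less likely can still be counted. For the remaining ones, we reduce to a family that can be destroyed by deleting few edges from a random graph. A cover can be built from a deletion rule if the rule is increasing. Our main observation is that, after adding noise, an {\it arbitrary} rule is whp dominated by an increasing one of similar cost. The proof of this adapts the global hypercontractivity method of Keevash, Lifshitz, Long, and Minzer~\cite{KLLM}.

The second is the {\it choice of the parts of $H$ that go into $G_0$}. A new vertex with $d$ embedded neighbours has only $O(1)$ possible images in expectation. Such extensions provide no gain to pay for a component in Theorem~\ref{th:fragmentation}, and powers of paths show that they cannot be avoided. We prove that $H$ has many small sets, called cells, each having only boundedly many disjoint short extensions of this kind, and none close to its root in the relevant sense. The counting argument is in the spirit of Burton and Keane~\cite{BK}.

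\subsection{Organisation.}
Cells are constructed in Section~\ref{sc:cells}. Section~\ref{sc:fragmentation} proves Theorem~\ref{th:fragmentation} and can be read on its own. We embed cells in the random graph in Section~\ref{sc:embedding} and prove Theorem~\ref{th:main} in Section~\ref{sc:proof}. Section~\ref{sc:questions} lists open questions.

\subsection{Notation.}
Graphs on $[n]$ are identified with their edge sets, and $V(T)$ is the set of non-isolated vertices of such a graph $T$. We write $\cG$ for the family of graphs on $[n]$ with maximum degree at most $\Delta$. A graph is {\it $\cF$-free} if no member of $\cF$ is a subset of it. An {\it embedding} is an injective homomorphism. Throughout, $n$ is large.

We often use two bounds for a graph of maximum degree at most $\Delta$. A given vertex lies in at most $\Delta^{2j}$ of its connected subgraphs with $j$ edges, since each is traced by a closed walk of length $2j$. Also, a connected graph with $j$ edges has at most $\Delta^j$ embeddings into it once the image of one vertex is fixed.

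\section{Many distant cells}
\label{sc:cells}

For $A\subset V(H)$, define the {\it deficiency} $\df(A):=d|A|-|E(H[A])|$. We call $H$ {\it sparse} if its maximum degree is at most $\Delta$ and $m_2(H)\leq d$. The latter condition says that $\df(A)\geq 2d-1$ whenever $|A|\geq 2$. A set with $\df(A)=2d-1$ is {\it rigid}; for instance, every edge is rigid.

In this section $H$ is a sparse graph on $n$ vertices, $r$ is large in terms of $d$ and $\Delta$, and $\Lambda:=\Delta^{3r}$. Balls of radius $2r$ have at most $\Lambda$ vertices. We record some simple facts.
\begin{itemize}
\item The function $\df$ is submodular and subadditive. If two rigid sets share at least two vertices, then their union is rigid, and every edge of the union lies in one of the two sets.
\item A set that spans an edge and has deficiency at most $2d$ is connected, since $3d-1>2d$.
\item By Hakimi's theorem~\cite{Hakimi}, a graph in which every set $A$ spans at most $d|A|$ edges has an orientation with out-degrees at most $d$.
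\end{itemize}
Fix such an orientation of $H$. An {\it exit} of $A$ is a vertex of $A$ with fewer than $d$ out-neighbours in $A$. Both the number of exits of $A$ and the number of edges directed out of $A$ are at most $\df(A)$.

A set $A$ with a root $x\in A$ is a {\it seed} if, for every $I\subset V(H)$ with $x\in I$ and $|I|\leq 2r$,
\begin{itemize}
\item[S1] if $\df(I)\leq 2d-1$, then $A$ contains $I$ and all neighbours of $I$;
\item[S2] if $\df(I)\leq 2d$ and $I$ spans an edge, then $I\subset A$.
\end{itemize}
A superset of a seed is a seed with the same root.

A {\it piece} of $A$ is a connected subgraph $F\subset H$ with between $1$ and $r$ edges that meets $A$ and has no edge inside $A$. Its {\it surplus} is
$$
\sur(F):=d|V(F)\setminus A|-|E(F)|,
$$
and it is {\it tight} if $\sur(F)=0$. Note that $\df(A\cup V(F))\leq\df(A)+\sur(F)$. An {\it $M$-cell} is a seed of deficiency at most $M$ that has no piece of negative surplus and no $M+1$ pairwise vertex-disjoint tight pieces.

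\begin{lemma}
\label{lm:cells}
There is $M=M(d,\Delta)$ such that $H$ has at least $n\Lambda^{-M}$ $M$-cells, each of size at most $\Lambda^M$, at pairwise distances greater than $2r$.
\end{lemma}

It is important that $M$ does not depend on $r$. We first find seeds.

\begin{claim}
\label{cl:seed}
There is $M_0=M_0(d,\Delta)$ such that every $Z\subset V(H)$ with $|Z|\leq n\Lambda^{-6}$ is disjoint from some seed $A$ with $|A|\leq\Lambda^5$ and $\df(A)\leq M_0$.
\end{claim}

\begin{proof}
We work in $H-Z$. The root $x$ will be at distance more than $2r$ from $Z$ in $H$, so it suffices to check S1 and S2 in $H-Z$. This requirement excludes at most $n\Lambda^{-5}$ vertices.

Consider the equivalence relation on edges generated by lying in a common rigid set of size at most $2r$. The vertex set of an equivalence class is a {\it cluster}. A cluster is rigid and spans exactly the edges of its class. Each vertex lies in at most $\Delta$ clusters, and we call it a {\it junction} if it lies in at least two. Let $t:=8d(d+1)\Delta$, and call a cluster {\it large} if it has more than $t$ vertices. Let $n_0$ be the number of vertices in no large cluster, let $n_1$ be the number of large clusters, and put $m:=\max\{n_0,n_1\}$.

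Let $P$ consist of the vertices in no large cluster and the exits of large clusters. Then $|P|\leq 2dm$, and every vertex outside $P$ has $d$ out-edges, all in one large cluster. Suppose that $u\notin P$ is a junction. Then some edge $u'\to u$ belongs to a cluster that contains no out-edge of $u$. This cluster has $u$ as an exit, so it is not large, and therefore $u'\in P$. Thus there are at most $(d+1)|P|\leq 2d(d+1)m$ junctions.

{\bf 1.} Suppose that $m\geq n\Lambda^{-4}$. For a vertex $x$, let $Q_x$ be the union of $\{x\}$ and the clusters containing $x$. If $m=n_0$, then $|Q_x|\leq\Delta t+1$ for at least $m$ vertices $x$. If $m=n_1$, then at most $m/4$ large clusters have more than $t$ junctions, and at most $m/4$ have more than $4\Delta\Lambda^4$ vertices. Each remaining large cluster has a vertex $x$ that is not a junction, and so it equals $Q_x$.

In both cases we have at least $m/2$ candidates for $x$. Hence we can choose $x$ far from $Z$ so that $|Q_x|\leq 4\Delta\Lambda^4$ and $\df(Q_x)=O(1)$, and so that the set $N$ of neighbours of $Q_x$ outside $Q_x$ has size $O(1)$.

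For $y\in N$, let $I_y$ be the union of all sets $I\supset\{x,y\}$ with $|I|\leq 2r$ and $\df(I)\leq 2d$. The pair $\{x,y\}$ is one of them. Since $y\notin Q_x$, every set of size at most $2r$ that contains $x$ and $y$ has deficiency at least $2d$. Adding the sets $I$ one at a time and using submodularity, we get $\df(I_y)\leq 2d$. Let $A:=Q_x\cup\bigcup_{y\in N}I_y$. Then $\df(A)=O(1)$ and $|A|\leq|Q_x|+|N|+\Lambda\leq\Lambda^5$. A set $I$ as in S1 lies in $Q_x$, so its neighbours lie in $A$. A set $I$ as in S2 is connected, so it either lies in $Q_x$ or meets $N$. In both cases it lies in $A$.

{\bf 2.} Suppose that $m<n\Lambda^{-4}$, and put $s:=\Lambda^2$. A cluster that is not large contains a junction or a vertex in no large cluster. So there are $O(m)$ clusters in total. Therefore only $O(n/s)$ vertices are isolated or lie in a cluster with fewer than $s$ vertices.

Let $u$ be any other vertex. Call $u$ {\it bad} if there is an edge $e_u$ at $u$ such that $u$ is an exit of every rigid set of size at most $4ds$ containing $e_u$. For a bad $u$, choose a rigid set $I_u\supset e_u$ with $s\leq|I_u|\leq 2s$. It exists because the cluster of $e_u$ can be grown from $e_u$ through rigid sets, adding at most $2r$ vertices at a time. No edge lies in $2d$ of the sets $I_u$, since their union would be a rigid set with $2d$ exits. Each $I_u$ spans at least $s-1$ edges, so there are $O(n/s)$ bad vertices.

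If $u$ is not bad, then every edge at $u$ lies in a rigid set of size at most $4ds$ that contains all $d$ out-edges of $u$. The union $R_u$ of these sets is rigid and contains all neighbours of $u$. Choose $x$ whose ball of radius $2r$ avoids $Z$ and all the $O(n/s)$ exceptional vertices above. Let $A$ be the union of $R_u$ over this ball. For adjacent $u,u'$, the sets $R_u$ and $R_{u'}$ share an edge, so $A$ is rigid. It has $O(\Lambda^3)$ vertices, and it is a seed because it contains the ball.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:cells}]
Apply Claim~\ref{cl:seed} repeatedly, with $Z$ the $2r$-neighbourhood of the seeds found so far. This gives at least $n\Lambda^{-12}$ seeds of deficiency at most $M_0$ at pairwise distances greater than $2r$.

More generally, suppose that $S_1,\ldots,S_m$ are seeds at pairwise distances greater than $2r$, where $m\geq n\Lambda^{-a}$ and $\df(S_i)\leq M'\leq M_0$. We will find at least $n\Lambda^{-2a-3}$ sets at pairwise distances greater than $2r$ that are either all $8M_0$-cells of size at most $4\Lambda^a$, or all seeds of deficiency at most $M'-1$. The second outcome can occur at most $M_0$ times in a row, so the lemma will follow.

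Call a set $Y$ disjoint from $S_i$ {\it $i$-closed} if each of its vertices has $d$ out-neighbours, all in $Y\cup S_i$. A directed path starting in $Y$ stays in $Y$ until it meets $S_i$. Moreover, $S_i$ can be reached from every vertex of $Y$, as otherwise the set of reachable vertices would have deficiency $0$. Let $Z_i$ be the union of the $i$-closed sets that avoid all the seeds, and let $A_i:=S_i\cup Z_i$. The preceding observations show that the sets $A_i$ are pairwise disjoint. Also, $\df(A_i)\leq\df(S_i)$.

Let $b_i$ be the largest number of vertex-disjoint pieces of $A_i$ with non-positive surplus. We show that
\begin{equation}
\label{eq:ends}
b_1+\ldots+b_m\leq 2M_0m.
\end{equation}
At most $M_0$ of these pieces contain an edge directed out of $A_i$. Let $F$ be any other, and let $W:=V(F)\setminus A_i$. All edges of $F$ have their tails in $W$, and $|E(F)|\geq d|W|$. So $F$ contains $d$ out-edges of each vertex of $W$, and $W\cup Z_i$ is $i$-closed. By the definition of $Z_i$, the set $W$ meets some seed $S_j$ with $j\neq i$. This $j$ is unique, because $F$ has at most $r$ edges.

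Take a directed path from $W\cap S_j$ that ends when it first meets $S_i$, and let $e$ be the edge on which it last leaves $S_j$. Then $e\in E(F)$. Consider the directed paths that start at the head of $e$ and stop at their first vertex in a seed. One of them ends in $S_i$, and all of them end in $S_i\cup S_j$. Hence $e$ determines $i$. Disjoint pieces give different edges $e$, and at most $M_0m$ edges are directed out of seeds. This proves~\eqref{eq:ends}.

Consequently, at least $m/2$ indices $i$ satisfy $b_i\leq 8M_0$ and $|A_i|\leq 4\Lambda^a$. If at least $m/4$ of these sets $A_i$ have no piece of negative surplus, we keep those; they are $8M_0$-cells. Otherwise, we keep the ones that have such a piece and add its vertices, which lowers the deficiency. If two kept sets are within distance $2r$, then the corresponding $A_i$ and $A_j$ are within distance $4r$. For each $i$ this holds for at most $4\Lambda^{a+2}$ indices $j$. A greedy choice therefore gives at least $m/(16\Lambda^{a+2})\geq n\Lambda^{-2a-3}$ sets, as required.
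\end{proof}

\section{Fragmentation: large deviations}
\label{sc:fragmentation}

In this section we prove Theorem~\ref{th:fragmentation}. Set
$$
\lambda:=n^{-\eta/7},\qquad \theta:=\frac{1}{\ln n},\qquad z:=\frac{1}{9\Delta^2},\qquad h:=\lceil 15/\eta\rceil,
$$
so that $\lambda^hn^2<1$. Constants depend only on $\Delta$ and $\eta$, and we always assume $0<p\leq\lambda$ and $L\geq 1$. Let $\mu_p$ be the distribution of $G(n,p)$. Note that $\mu_p(X)p^{|T|}\leq\mu_p(X\cup T)$ when $X\cap T=\varnothing$.

\subsection{Counting fragments}
If $S\in\cG$ has at most $k$ edges, then summing component by component gives
$$
\sum_{T\subset S}(ez)^{|T|}\lambda^{c(T)}\leq\exp\Bigl(2k\lambda\sum_{j\geq 1}(ez\Delta^2)^j\Bigr)\leq e^{\lambda k}.
$$
Therefore
\begin{equation}
\label{eq:subgraphs}
\sum_{T\subset S,\ |T|\geq\lambda k}z^{|T|}\lambda^{c(T)}\leq 1.
\end{equation}
The next two claims combine~\eqref{eq:subgraphs} with the argument of Park and Pham~\cite{PP}.

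\begin{claim}
\label{cl:encoding}
For every graph $X$, let $\cT(X)$ be a family of graphs disjoint from $X$, each with at least $\lambda k$ edges. Let $\mathcal Z$ be the set of all graphs $X\cup T$ with $T\in\cT(X)$. Suppose that every $Z\in\mathcal Z$ is assigned a graph $S(Z)\in\cG$ with at most $k$ edges, so that $T\subset S(X\cup T)$ whenever $T\in\cT(X)$. Then $\E w_{zp,\lambda}(\cT(X))\leq\mu_p(\mathcal Z)$ for $X\sim G(n,p)$.
\end{claim}

\begin{proof}
The pair $(X,T)$ is determined by $Z=X\cup T$ and $T$. Its contribution is at most $\mu_p(Z)z^{|T|}\lambda^{c(T)}$. Now apply~\eqref{eq:subgraphs} to each $S(Z)$.
\end{proof}

\begin{claim}
\label{cl:PP}
For every $\cB\subset\cG$ there is a family $\cC$, possibly containing the empty graph, such that every member of $\cB$ contains a member of $\cC$ and
$$
w_{zp/h,\lambda}(\cC)\leq(h+1)\,\Prob(G(n,p)\text{ is not $\cB$-free}).
$$
\end{claim}

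\begin{proof}
Denote the last probability by $\alpha$. Let $X_1,\ldots,X_h\sim G(n,p/h)$ be independent, let $k_i:=\lambda^in^2$, and let $\cB_0:=\cB$. In round $i$, take the inclusion-minimal graphs among $S\setminus X_i$, $S\in\cB_{i-1}$. Those with more than $k_i$ edges go into $\cC$, and the others form $\cB_i$. At the end, add $\cB_h\subset\{\varnothing\}$ to $\cC$.

If $T$ is minimal in round $i$, then every member of $\cB_{i-1}$ inside $X_i\cup T$ contains $T$. So Claim~\ref{cl:encoding} applies, conditionally on the earlier rounds. The expected weight added in round $i$ is thus at most the probability that $X_i$ contains a member of $\cB_{i-1}$. This is at most $\alpha$, since $X_1\cup\ldots\cup X_i$ then contains a member of $\cB$. Similarly, $\Prob(\varnothing\in\cB_h)\leq\alpha$. Hence some outcome has the required weight.
\end{proof}

\subsection{Increasing majorants}
The first step of the next proof is a greedy decomposition of the kind used for spread approximations~\cite{KZ}. The second is a version of global hypercontractivity~\cite{KLLM}. We use Bonami's inequality~\cite{Bonami}: for independent uniform signs $\xi_e$, real numbers $a_R$, and an integer $k\geq 1$,
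$$
\E\Bigl(\sum_Ra_R\prod_{e\in R}\xi_e\Bigr)^{2k}\leq\Bigl(\sum_R(2k-1)^{|R|}a_R^2\Bigr)^k.
$$

\begin{claim}
\label{cl:majorant}
There is a constant $\rho\in(0,1/2)$ with the following property. Let $X$ and $Y$ be independent binomial random subsets of a finite set, such that $X$ has density $\rho p$ and $Z:=X\cup Y$ has density $p$. For every set function $f$ with values in $[0,1]$ there is an increasing set function $\psi\geq 0$ such that
$$
\E\psi(Z)\leq\lambda^{-1}\E f(Z)\qquad\text{and}\qquad\Prob\bigl(\E[f(Z)\mid X]>\psi(X)+\theta/4\bigr)\leq n^{-3}.
$$
\end{claim}

\begin{proof}
Start with $f_0:=f$. As long as some set $R$ has $\E f_0(Z\cup R)>\lambda2^{|R|}$, record $R$ and redefine $f_0$ to be zero on all supersets of $R$. This lowers $\E f_0(Z)$ by more than $\lambda(2p)^{|R|}$. When the process stops, let $\psi(X):=\sum_Rp^{|R\setminus X|}$, where the sum is over the recorded sets. Then $\psi$ is increasing, $\E\psi(Z)\leq\sum_R(2p)^{|R|}\leq\lambda^{-1}\E f(Z)$, and
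$$
\E[f(Z)\mid X]\leq\psi(X)+\bar f_0(X),\qquad\text{where }\bar f_0(X):=\E[f_0(Z)\mid X].
$$
Let $k:=\lceil 28/\eta\rceil$ and $\rho:=(17k)^{-k}$. Since $\lambda^k\leq n^{-4}$, by Markov's inequality it is enough to prove that $\E\bar f_0(X)^{2k}\leq\lambda^k$.

Write $f_0(Z)=\sum_Rb_R\prod_{e\in R}(Z_e-p)$, where $Z_e$ is the indicator of $e\in Z$. For any set $J$, orthogonality, the Cauchy--Schwarz inequality, and the stopping rule give
\begin{align}
\sum_{R\supset J}b_R^2(p/2)^{|R\setminus J|}
&\leq\E\Bigl(\sum_{I\subset J}(-1)^{|J\setminus I|}f_0((Z\setminus J)\cup I)\Bigr)^2\notag\\
&\leq 2^{|J|}\sum_{I\subset J}(1-p)^{-|J\setminus I|}\,\E f_0(Z\cup I)\leq\lambda8^{|J|}.
\label{eq:derivative}
\end{align}

Let $p'$ be the density of $Y$. Then $\bar f_0(X)=\sum_Rb_R(1-p')^{|R|}\prod_{e\in R}(X_e-\rho p)$. By Jensen's inequality, the $2k$-th moment does not decrease if we replace every $X_e-\rho p$ by $X_e-X'_e$, where $X'$ is an independent copy of $X$. Given $X\triangle X'$, the non-zero differences are independent uniform signs. So Bonami's inequality yields
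$$
\E\bar f_0(X)^{2k}\leq\E\Bigl(\sum_{R\subset X\triangle X'}(2k)^{|R|}b_R^2\Bigr)^k\leq\Sigma_k(2\rho p),
$$
where
$$
\Sigma_j(t):=\sum_{R_1,\ldots,R_j}t^{|R_1\cup\ldots\cup R_j|}\prod_{i=1}^j(2k)^{|R_i|}b_{R_i}^2,\qquad\Sigma_0(t):=1.
$$
Suppose that $2kt\leq p/2$. Grouping the sets $R$ by $J=R\cap W$ and using~\eqref{eq:derivative}, we get, for every $W$,
$$
\sum_Rt^{|R\setminus W|}(2k)^{|R|}b_R^2\leq\lambda\sum_{J\subset W}(16k)^{|J|}\leq\lambda(17k)^{|W|}.
$$
Thus $\Sigma_j(t)\leq\lambda\Sigma_{j-1}(17kt)$. The choice of $\rho$ allows us to apply this $k$ times, starting from $t=2\rho p$, which completes the proof.
\end{proof}

\subsection{Families destroyed by few deletions}

\begin{claim}
\label{cl:deletion}
There is a constant $C_1\geq 1$ with the following property. Let $\cA\subset\cG$, let $\mathbf Z\sim G(n,p)$, and let $\mathbf D\subset\mathbf Z$ be a random graph with $\E|\mathbf D|\leq L$. Suppose that, in every outcome, each $A\in\cA$ has more than $\theta|A|$ edges outside $\mathbf Z\setminus\mathbf D$. Then $\cA$ has a cover $\cC$ with $w_{p/C_1,\lambda}(\cC)\leq L\lambda^{-3}$.
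\end{claim}

\begin{proof}
Let $C_1:=2h/(z\rho)$ and $w:=w_{p/C_1,\lambda}$. For each pair $e$, define $f_e(Z):=\Prob(e\in\mathbf D\mid\mathbf Z=Z\cup\{e\})$. This function does not depend on whether $e\in Z$, and $p\sum_e\E f_e(\mathbf Z)\leq L$. Apply Claim~\ref{cl:majorant} to $f_e$ on the set of pairs other than $e$, and let $\psi_e$ be the resulting function. Write $\mathbf Z=X\cup Y$ as in that claim. Call $X$ {\it good} if $\E[f_e(\mathbf Z)\mid X]\leq\psi_e(X)+\theta/4$ for every $e$. This has probability at least $1-1/n$.

By assumption, $|A\setminus Z|+\sum_{e\in A}f_e(Z)>\theta|A|$ for all $Z$ and all $A\in\cA$. Say that $A$ is {\it quiet in $Z$} if $A\subset Z$ and $\psi_e(Z)\leq\theta/4$ for all $e\in A$. Averaging the last inequality over $Y$ and using that $\psi_e$ is increasing, we obtain:
\begin{equation}
\label{eq:quiet}
\text{if $X$ is good and $A\in\cA$ is quiet in $X\cup A$, then $|A\setminus X|>\theta|A|/2$.}
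\end{equation}
We build the cover from $X$ in two parts.

{\bf 1.} For each $e$, let $\cB_e$ consist of all $J\in\cG$ with $e\notin J$ and $\psi_e(X\cup J)>\theta/4$. If $A$ is not quiet in $X\cup A$, then $A\setminus\{e\}\in\cB_e$ for some $e\in A$. Let $X'\sim G(n,p/2)$ be independent of $X$. The density of $X\cup X'$ is at most $p$. So the probability, over $X$ and $X'$, that $X'$ is not $\cB_e$-free is at most $4\E f_e(\mathbf Z)/(\theta\lambda)$.

Apply Claim~\ref{cl:PP} to $\cB_e$ with density $p/2$, and add $e$ to every graph of the resulting family. Adding an edge multiplies $w$ by at most $p/\lambda$. Taking the union over $e$, we cover all $A$ that are not quiet in $X\cup A$, with expected weight at most $4(h+1)L/(\theta\lambda^2)$.

{\bf 2.} For each power of two $k$, let $\cA_k:=\{A\in\cA:\ k/2<|A|\leq k\}$. Let $X$ be good, and let $A\in\cA_k$ be quiet in $X\cup A$. Choose an inclusion-minimal $T\subset A\setminus X$ such that some member of $\cA_k$ is quiet in $X\cup T$, and put $T$ into the cover.

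Let $A'\in\cA_k$ be any graph that is quiet in $X\cup T$. As the functions $\psi_e$ are increasing, $A'$ is quiet in $X\cup A'$. Hence $A'\setminus X=T$ by minimality, and $|T|>\theta k/4\geq\lambda k$ by~\eqref{eq:quiet}. So Claim~\ref{cl:encoding} applies, with $S(Z)$ any member of $\cA_k$ that is quiet in $Z$, and with $\cT(X)=\varnothing$ when $X$ is not good. Each $k$ therefore contributes expected weight at most $1$.

The total expected weight is $O(L\lambda^{-2}\ln n)$, so some good $X$ gives the required cover.
\end{proof}

\subsection{Rare graphs}
Let $Y$ be distributed as $G(n,p)$ conditioned on some event, and let $w:=w_{p/(2C_1),\lambda}$. Call a non-empty $T\in\cG$ {\it rare} if
$$
\Prob(|T\setminus Y|\leq\theta|T|)\leq\lambda^48^{-|T|}w(T).
$$

\begin{claim}
\label{cl:rare}
If the conditioning event has probability at least $e^{-L}$, then the rare graphs have a cover $\cC$ with $w(\cC)\leq L\lambda^{-5}$.
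\end{claim}

\begin{proof}
We first couple $Y$ with $\mathbf Z\sim G(n,p/2)$, as in Marton's method~\cite{Marton}. Reveal the pairs in order, and let $p_e$ be the conditional probability that $e\in Y$. With independent uniform $U_e\in[0,1]$, put $e$ into $Y$ if $U_e<p_e$, and into $\mathbf Z$ if $U_e<p/2$. The relative entropy of $Y$ with respect to $G(n,p)$ is at most $L$. By the chain rule, it is the expected sum of the relative entropies of $\mathrm{Ber}(p_e)$ with respect to $\mathrm{Ber}(p)$. When $p_e\leq p/2$, such a term is at least $(p-p_e)^2/(2p)\geq p/8$. Hence
$$
\E|\mathbf Z\setminus Y|=\sum_e\E\max\{p/2-p_e,0\}\leq 4L.
$$

Next we use a sampling argument of the type introduced by Clarkson~\cite{Clarkson}. Let $L':=L\lambda^{-4}$. Split any family of rare graphs into classes according to the number of edges $m$ and the number of components $c$, and let $w_{m,c}$ be the common weight in a class. We show that some family of weight at most $L'$ covers all but a $2^{-m}$-fraction of each class. A class has at most $n^{2m}$ members, so repeating this $O(\ln n)$ times proves the claim.

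Deleting an edge does not decrease $w$, because $p\leq\lambda$. So, in a family of weight at most $L'$, at most $L'/w_{m,c}$ graphs are contained in members of the class $(m,c)$. There are at most $n^{2mL'/w_{m,c}}$ possibilities for this subfamily. From each non-empty class, sample $\lceil 4m2^mL'\ln n/w_{m,c}\rceil$ members independently and uniformly. The probability that one of these subfamilies covers the sample but misses more than a $2^{-m}$-fraction of the class is at most $n^{-2mL'/w_{m,c}}\leq n^{-4}$. Fix samples for which this happens in no class, and let $\cA$ be their union. It remains to cover $\cA$ with weight at most $L'$.

Let $\mathbf D$ consist of $\mathbf Z\setminus Y$ and of $\mathbf Z\cap T$ for all $T\in\cA$ with $|T\setminus Y|\leq\theta|T|$. Then every $T\in\cA$ has more than $\theta|T|$ edges outside $\mathbf Z\setminus\mathbf D$. Since the members of $\cA$ are rare and $c\leq m$,
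$$
\E|\mathbf D|\leq 4L+5L'\lambda^4\ln n\sum_{m\geq 1}m^34^{-m}\leq L/\lambda.
$$
Claim~\ref{cl:deletion} now gives the desired cover.
\end{proof}

\subsection{Proof of Theorem~\ref{th:fragmentation}}
The following claim describes one round.

\begin{claim}
\label{cl:round}
There is a constant $C_2$ with the following property. Suppose that all members of $\cF\subset\cG$ have at most $k$ edges, and that $G(n,2p)$ is $\cF$-free with probability at least $e^{-L}$. Then $\cF$ has a cover $\cF'\cup\cC$ such that
\begin{itemize}
\item $\cF'\subset\cG$, and all members of $\cF'$ have at most $\lambda k$ edges;
\item $G(n,p)$ is $\cF'$-free with probability at least $e^{-3L}$;
\item $w_{p/C_2,\lambda^2}(\cC)\leq L\lambda^{-6}$.
\end{itemize}
\end{claim}

\begin{proof}
Let $\pi(X)$ be the probability that $X\cup G(n,p)$ is $\cF$-free, and let $\bar\pi:=\sum_X\mu_p(X)\pi(X)\geq e^{-L}$. Choose $X$ with probability $\mu_p(X)\pi(X)/\bar\pi$. With probability at least $3/4$, we have $\pi(X)\geq\bar\pi/4\geq e^{-3L}$.

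The inclusion-minimal graphs among $S\setminus X$, $S\in\cF$, are non-empty and cover $\cF$. Let $\cF'$ consist of those with at most $\lambda k$ edges. Then $G(n,p)$ is $\cF'$-free with probability at least $\pi(X)$. Let $Y$ be $G(n,p)$ conditioned on $X\cup Y$ being $\cF$-free. If $\pi(X)\geq e^{-3L}$, then Claim~\ref{cl:rare} covers the rare graphs with weight at most $3L\lambda^{-5}$. It remains to bound the weight of the family $\cT(X)$ of minimal graphs that have more than $\lambda k$ edges and are not rare.

For $T\in\cT(X)$, the union bound gives
$$
\lambda^48^{-|T|}w(T)<\sum_{B\subset T,\ |B|\leq\theta|T|}p^{|T\setminus B|}\,\frac{\pi(X\cup(T\setminus B))}{\pi(X)}.
$$
Put $C_2:=16e^3C_1/z$. Write $X':=X\cup(T\setminus B)$, and note that $e^{-3|T|}\leq n^{-3|B|}$. We obtain
$$
\E w_{p/C_2,\lambda^2}(\cT(X))\leq\lambda^{-4}\sum_{X,T,B}\frac{\mu_p(X')\pi(X')}{\bar\pi}\,n^{-3|B|}z^{|T|}\lambda^{c(T)}.
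$$
The triple $(X,T,B)$ is determined by $(X',B,T)$. The graph $X'\cup B=X\cup T$ contains a member of $\cF$, and by minimality every such member contains $T$. So, for fixed $X'$ and $B$, we may sum over $T$ using~\eqref{eq:subgraphs}. Since $\sum_Bn^{-3|B|}\leq(1+n^{-3})^{n^2}\leq 2$, the expectation is at most $2\lambda^{-4}$.

By Markov's inequality, some $X$ has both $\pi(X)\geq e^{-3L}$ and $w_{p/C_2,\lambda^2}(\cT(X))\leq 4\lambda^{-4}$. Let $\cC$ consist of $\cT(X)$ and the cover of the rare graphs.
\end{proof}

Let $C:=2^hC_2$, and suppose that $G(n,Cq)$ is $\cF$-free with probability at least $e^{-L}$. Note that $Cq\leq\lambda$. Starting from $k=n^2$, apply Claim~\ref{cl:round} $h$ times, each time to the family $\cF'$ from the previous round. The last family consists of non-empty graphs with at most $\lambda^hn^2<1$ edges, so it is empty. Hence the families $\cC$ from the $h$ rounds together cover $\cF$. Their total $w_{q,n^{-\eta}}$-weight is at most $h3^hL\lambda^{-6}\leq Ln^{\eta}$. This proves Theorem~\ref{th:fragmentation}.\qed

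\section{Cells in the random graph}
\label{sc:embedding}

We now fix the parameters for the rest of the paper. Let $M$ be as in Lemma~\ref{lm:cells}, and set
$$
\gamma:=\frac{1}{4dM},\qquad g:=n^{\gamma/100},\qquad r:=\lceil\log_Kn\rceil.
$$
The constant $K$ is chosen so large that $\Lambda^{M+2}\leq g$ and $40^{r+1}\leq g$. Let $C_0:=500\Delta^3K$, $p_0:=C_0n^{-1/d}$, and $G_0\sim G(n,p_0)$. Split $[n]$ as evenly as possible into 14 parts $V_{a,j}$, where $a\in\{0,1\}$ and $j\in[7]$.

For a sparse graph $R$ with root $x$ and a non-empty set $D\subset V(R)\setminus\{x\}$, let $\tau(D)$ be the minimum of $2d+1$ and all values $\df(I)$ with $D\cup\{x\}\subset I\subset V(R)$ and $|I|\leq r$.

\begin{claim}
\label{cl:embedding}
Whp the following holds for all choices of
\begin{itemize}
\item a sparse graph $R$ with at most $g$ vertices and a root $x$;
\item a family $\cD$ of at most $g$ non-empty subsets of $V(R)\setminus\{x\}$, each of size at most $r+1$;
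\item a part $V$, a non-empty set $U\subset[n]\setminus V$, and $S\subset V$ with $|S|\leq\min\{|U|n^{1/6},n/100\}$.
\end{itemize}
There is a random embedding $\varphi$ of $R$ into $G_0$ that sends $x$ into $U$ and all other vertices into $V\setminus S$, such that
$$
\Prob(\varphi|_D=\sigma)\leq 2g^3n^{1-\tau(D)/d}\quad\text{for all }D\in\cD\text{ and }\sigma:D\to[n].
$$
\end{claim}

We use two standard tools. Let $X$ count the sets from a given list (repetitions allowed) that lie in a binomial random set.
\begin{itemize}
\item {\it Janson's inequality}~\cite[Theorem 2.14]{JLR}: $\Prob(X\leq\E X/2)\leq\exp(-(\E X)^2/(8\bar\Delta))$. Here $\bar\Delta$ is the expected number of ordered intersecting pairs of listed sets, not necessarily distinct, that are both present.
\item {\it The deletion lemma} of R\"odl and Ruci\'nski (see~\cite[Section 2.6]{JLR}): if the sets have size at most $s$, then with probability at least $1-2^{-j}$ one can make $X\leq 2\E X$ by deleting at most $js$ elements. Indeed, otherwise at least $(2\E X)^j$ ordered $j$-tuples of disjoint listed sets are present, while their expected number is at most $(\E X)^j$.
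\end{itemize}

\begin{proof}[Proof of Claim~\ref{cl:embedding}]
Fix the data, and let $u:=|U|$. Call an injection $V(R)\to[n]$ {\it allowed} if it sends $x$ into $U$ and the other vertices into $V\setminus S$. Let $\Phi$ be a uniformly random allowed map, and let $\varphi$ be a fixed one. Given the images of any other vertices, $\Phi$ sends a non-root vertex to a prescribed place with probability at most $20/n$.

Let $J\subset R$ be connected, with $v$ vertices and $j\geq 1$ edges. Then $\Prob(\Phi(J)\subset\varphi(R))\leq g\Delta^j\frac{20}{u}\left(\frac{20}{n}\right)^{v-1}$, and sparsity gives $n^{1-v+j/d}\leq n^{-1/2}$. Multiplying this bound by $p_0^{-j}$ and summing over $J$, we get at most
\begin{equation}
\label{eq:overlap}
\frac{20g^2}{u\sqrt n}\sum_{j\geq 1}\Bigl(\frac{20\Delta^3}{C_0}\Bigr)^j\leq\frac{g^2}{u\sqrt n}.
\end{equation}
The probability bounds multiply over components. So the sum over all non-empty edge sets $J\subset E(R)$ is at most $2g^2/(u\sqrt n)$.

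Let $\mu$ be the expected number of allowed embeddings of $R$ into $G_0$. We have just shown that $\bar\Delta\leq 2\mu^2g^2/(u\sqrt n)$. Any given $un^{1/4}$ pairs are used by only an $o(1)$-fraction of the allowed maps. Apply Janson's inequality to the remaining maps, and take a union bound over the sets of pairs. With probability at least $1-\exp(-un^{1/3})$,
\begin{equation}
\label{eq:robust}
\text{at least $\mu/4$ allowed embeddings survive the deletion of any $un^{1/4}$ edges of $G_0$.}
\end{equation}

Next, fix $D\in\cD$. The expected number of ordered pairs of allowed embeddings that agree on $D$ is at most
$$
\mu^2\max_{\varphi}\sum_{J\subset E(R)}p_0^{-|J|}\,\Prob\bigl(\Phi|_D=\varphi|_D,\ \Phi(J)\subset\varphi(R)\bigr).
$$
By~\eqref{eq:overlap}, the components of $J$ that avoid $D$ contribute a factor of at most $2$. Suppose that all components of $J$ meet $D$. Let $I:=V(J)\cup D\cup\{x\}$ and $\delta:=d|I|-|J|$, so that $\delta\geq\df(I)\geq 2d-1$. The corresponding term is at most
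$$
p_0^{-|J|}\Delta^{|J|}(20/n)^{|I|-1}\leq 20^{|D|}(20\Delta/C_0)^{|J|}n^{1-\delta/d}.
$$
If $\delta<\tau(D)$, then $|I|>r$ and $\delta\leq 2d$, and hence $|J|\geq r$. As $K^r\geq n$, we have $n^{-\delta/d}\leq K^{|J|}n^{-\tau(D)/d}$ in all cases. Moreover, the sum of $(20\Delta K/C_0)^{|J|}$ over these $J$ is at most $2^{|D|}$. So the expected number of pairs is at most $2g\mu^2n^{1-\tau(D)/d}$.

Apply the deletion lemma to these pairs, for each $D$, with $j=\lceil un^{1/5}\rceil$. In total we delete at most $\Delta g^2j\leq un^{1/4}$ edges. Let $\nu$ be the uniform distribution on the surviving allowed embeddings. By~\eqref{eq:robust},
$$
\sum_{\sigma}\nu(\varphi|_D=\sigma)^2\leq 64gn^{1-\tau(D)/d}.
$$
Hence the maps $\sigma$ with $\nu(\varphi|_D=\sigma)>g^3n^{1-\tau(D)/d}$ have total probability at most $64/g^2$. Conditioning $\nu$ to avoid them, for all $D\in\cD$, gives the required distribution.

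The failure probability is $\exp(-\Omega(un^{1/5}))$, and there are $\exp(O(un^{1/6}\ln n))$ choices of the data with $|U|=u$. A union bound completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}
\label{sc:proof}

Let $\eta:=\gamma/10$ and $q:=10^4\Delta K^{M+2}n^{-1/d}$. Fix a graph $G_0$ with the property in Claim~\ref{cl:embedding}. For a sparse graph $H$ on $n$ vertices, let
$$
\cF_H:=\{\varphi(H)\setminus G_0:\ \varphi\text{ is a bijection from }V(H)\text{ to }[n]\}.
$$

\begin{lemma}
\label{lm:nocover}
Every cover $\cC$ of $\cF_H$ satisfies $w_{q,n^{-\eta}}(\cC)>n^{1+2\eta}$.
\end{lemma}

This lemma implies Theorem~\ref{th:main}. Indeed, apply Theorem~\ref{th:fragmentation} with $L=2\Delta n\ln n$. An independent $G_1\sim G(n,Cq)$ is $\cF_H$-free with probability at most $n^{-2\Delta n}$, and there are at most $n^{\Delta n}$ graphs $H$. So whp $G_0\cup G_1$ contains all of them, and its edge probability is $O(n^{-1/d})$.

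To prove the lemma, let $\cC\subset\cG$ be a family of non-empty graphs with $w_{q,n^{-\eta}}(\cC)\leq n^{1+2\eta}$. We shall find a member of $\cF_H$ that is $\cC$-free. Set
$$
\omega(T):=(q/8)^{|T|}n^{-\gamma c(T)},\qquad\varepsilon:=n^{-\gamma/5}.
$$
Since $c(T)\geq 1$ for $T\in\cC$,
\begin{equation}
\label{eq:total}
\sum_{T\in\cC}8^{|T|}\omega(T)\leq n^{1-0.7\gamma}.
\end{equation}
The {\it load} of a vertex $u\in[n]$ is the total weight of the graphs $T\in\cC$ with $u\in V(T)$. Let $B$ be the set of {\it heavy} vertices, those with $\omega$-load greater than $\varepsilon$. By~\eqref{eq:total}, $|B|\leq n^{1-\gamma/2}$.

\subsection{Covering heavy vertices}
Lemma~\ref{lm:cells} gives at least $n/g\geq|B|$ cells, each of size at most $g$, at pairwise distances greater than $2r$. For a cell $A$ with root $x$, let $\partial A$ be the set of its vertices that have a neighbour outside $A$. By S1, $x\notin\partial A$.

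We will use Claim~\ref{cl:embedding} with $R=H[A]$. The family $\cD$ consists of the singletons in $\partial A$ and the sets $V(F)\cap A$ for tight pieces $F$. There are at most $\Lambda^{M+1}$ pieces, so $|\cD|\leq g$. By S1, $\tau(\{y\})\geq 2d$ for $y\in\partial A$. For a tight piece $F$, we have $\tau(V(F)\cap A)=2d+1$. Otherwise some $I\subset A$ containing $x$ and $V(F)\cap A$ has $|I|\leq r$ and $\df(I)\leq 2d$, and then $I\cup V(F)$ violates S2. Thus the random embedding $\varphi$ from Claim~\ref{cl:embedding} satisfies
\begin{equation}
\label{eq:boundary}
\Prob(\varphi(\partial A)\cap B\neq\varnothing)\leq 2g^4|B|/n=o(1).
\end{equation}
Say that $\varphi$ {\it catches} $T\in\cC$ if some tight piece $F$ of $A$ has an embedding into $T$ that agrees with $\varphi$ on $V(F)\cap A$. Each piece has at most $2|T|\Delta^r\leq g|T|$ embeddings into $T$. Since $\gamma M=1/(4d)$,
\begin{equation}
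\label{eq:catch}
n^{\gamma M}\,\Prob(\varphi\text{ catches }T)\leq 2g^5|T|n^{-1-3/(4d)}\leq\tfrac12|T|n^{-1-1/(2d)}.
\end{equation}

We now embed one cell for each vertex of $B$, with the root sent to that vertex. Let $V_a:=\bigcup_jV_{a,j}$. For each $a\in\{0,1\}$, we treat $B\cap V_{1-a}$ in seven stages. Let $U$ be the set of its vertices that are not yet images of roots, and let $U_j$ be this set at the start of stage $j$. As long as $U\neq\varnothing$ and $|U|\geq|U_j|n^{-1/7}$, take a new cell and embed it using Claim~\ref{cl:embedding}. Here $V=V_{a,j}$, and $S$ is the set of images of non-root vertices chosen so far in this stage. The claim applies because $|S|\leq g|U_j|\leq\min\{|U|n^{1/6},n/100\}$. After seven stages, $U$ is empty. The images of all non-root vertices are distinct, although some may coincide with images of roots.

During this process we update the weights. Whenever a new embedding catches $T$, we multiply the weight of $T$ by $n^{\gamma M}$. Let $\omega^*$ denote the final weights. Call $T$ {\it small} if $|T|\leq\ln^2n$. At each step, we condition the random embedding on two events:
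\begin{itemize}
\item $\varphi(\partial A)\cap B=\varnothing$;
\item the total weight of the small graphs grows by at most $\varepsilon$.
\end{itemize}
The total weight of the small graphs then stays below $n$. So~\eqref{eq:boundary},~\eqref{eq:catch}, and Markov's inequality show that both events hold with probability at least $1/2$. Therefore, given the past, one step increases the weight of any $T$ in expectation by at most $|T|n^{-1-1/(2d)}$ times its current value.

\begin{claim}
\label{cl:loads}
With positive probability, $\omega^*(\cC)\leq\varepsilon n$ and every vertex outside $B$ has $\omega^*$-load at most $4\varepsilon\ln n$.
\end{claim}

\begin{proof}
There are at most $n$ steps, so $\E\omega^*(T)\leq e^{|T|}\omega(T)$. By~\eqref{eq:total}, whp the graphs that are not small have total final weight at most $\varepsilon$. In that case $\omega^*(\cC)\leq n^{1-0.7\gamma}+(|B|+1)\varepsilon\leq\varepsilon n$.

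Fix $u\notin B$, and follow its load from small graphs until it first exceeds $3\varepsilon\ln n$. It starts at no more than $\varepsilon$. Its increments lie in $[0,\varepsilon]$, and their conditional expectations sum to at most $3\varepsilon n^{-1/(2d)}\ln^3n\leq\varepsilon/2$. Since $e^t\leq 1+2t$ on $[0,1]$, the total increase $\xi$ satisfies $\E e^{\xi/\varepsilon}\leq e$. So this load exceeds $3\varepsilon\ln n$ with probability at most $e^2n^{-3}$. A union bound over $u$ completes the proof.
\end{proof}

Fix such an outcome. We make the images of the cells disjoint by discarding some cells. For $v,v'\in B$, call $v$ the {\it parent} of $v'$ if $v'$ is the image of a non-root vertex of the cell rooted at $v$. A vertex has at most one parent, and the parent lies on the other side of the partition $V_0\cup V_1$. If the chain of ancestors of $v$ ends after finitely many steps, keep the cell rooted at $v$ when the number of steps is even. If the chain never ends, keep it when $v\in V_0$. Then a cell is discarded exactly when its root has a parent whose cell is kept.

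Let $A^*$ be the union of the kept cells. Their embeddings combine into an embedding $\varphi_0$ of $H[A^*]$ into $G_0$. Let $H^-$ be obtained from $H$ by deleting all edges inside $A^*$. Every vertex of $B$ lies in $\varphi_0(A^*)$, and its preimage is isolated in $H^-$.

\subsection{Embedding the rest}
Extend $\varphi_0$ to a uniformly random bijection $\varphi:V(H)\to[n]$. Call the vertices of $V(H)\setminus A^*$ and of $[n]\setminus\varphi_0(A^*)$ {\it free}. There are at least $n/2$ free vertices on each side.

We use the local lemma of Lu and Sz\'ekely~\cite{LS} in the following form. Suppose that each event $E$ in some collection prescribes the values of a uniformly random bijection on a set of vertices. Join two events if their prescriptions share a vertex of the domain or of the range. If there are $x_E\in[0,1)$ with $\Prob(E)\leq x_E\prod_{E'\sim E}(1-x_{E'})$ for all $E$, then with positive probability none of the events occurs.

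Call an embedding $\iota$ of a graph $T\in\cG$ into $H^-$ {\it compatible} if it agrees with $\varphi_0^{-1}$ on $V(T)\cap\varphi_0(A^*)$ and sends free vertices to free vertices. For each $T\in\cC$ and each compatible $\iota$, let $E=E(T,\iota)$ be the event that $\varphi\circ\iota$ is the identity on $V(T)$. If none of these events occurs, then $\varphi(H^-)$ is $\cC$-free. Hence so is $\varphi(H)\setminus G_0$, as required.

Let $f(T)$ be the number of free vertices of $T$. Then $\Prob(E)\leq(6/n)^{f(T)}$, and we set $x_E:=(12/n)^{f(T)}$. Note that $f(T)\geq 1$ and $V(T)\cap B=\varnothing$ whenever $T$ has a compatible embedding. Since $(3/4)^2>1/2$, the next claim verifies the hypothesis of the local lemma. It therefore completes the proof of Lemma~\ref{lm:nocover} and of Theorem~\ref{th:main}.

\begin{claim}
For every free vertex, on either side, the sum of $x_E$ over the events involving it is at most $1/4$.
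\end{claim}

\begin{proof}
Let $T\in\cC$ have a compatible embedding, and let $J$ be a component of $T$ with $j$ edges. Put $s:=df(J)-j$, so that $(12/n)^{f(J)}\leq(144n^{-1/d})^jn^{-s/d}$. Let $x(J)$ be $(12/n)^{f(J)}$ times the number of compatible embeddings of $J$. There are three types of components.

{\bf 1.} All vertices of $J$ are free. Then $s\geq 2d-1$ by sparsity, and there are at most $n\Delta^j$ embeddings. So $x(J)\leq(q/64)^jn^{-1/2}$. At most $2j\Delta^j$ of the embeddings use a given vertex of $H$, so restricting to those gains a factor $2j/n$ in this bound.

{\bf 2.} $J$ meets $\varphi_0(A^*)$, and $j\leq r$. There are at most $\Delta^j$ compatible embeddings. Each maps $J$ to a piece of one and the same cell, and this piece has surplus $s$, so $s\geq 0$. If $s\geq 1$, then $x(J)\leq(q/64)^jn^{-1/d}$. If $s=0$, then $x(J)\leq(q/64)^j$, and the embedding of this cell catches $T$. For each cell, $T$ has at most $M$ components with $s=0$, since a compatible embedding of $T$ maps them to disjoint tight pieces.

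{\bf 3.} $J$ meets $\varphi_0(A^*)$, and $j>r$. Again there are at most $\Delta^j$ compatible embeddings. The cells are more than $2r$ apart, so an image of $J$ meets at most $j/r$ of them. Its union with these cells has deficiency at most $Mj/r+s$. Thus $s\geq-Mj/r$ and $n^{-s/d}\leq K^{Mj}$. As $K^{2j}\geq n^2$, we get $x(J)\leq(q/64)^jn^{-2}$.

Every component gains a factor of at least $n^{-\gamma}$, except for at most $M$ components for each embedded cell that catches $T$. Multiplying the bounds over the components, we obtain
$$
\sum_{\iota}x_{E(T,\iota)}\leq 8^{-|T|}\omega^*(T).
$$
A free vertex of $[n]$ lies outside $B$. By Claim~\ref{cl:loads}, its sum is at most $4\varepsilon\ln n$.

Now let $y$ be a free vertex of $H$. If $y$ lies in the image of a component of type~2, then $T$ contains a vertex of $\varphi_0(A)\setminus B$, where $A$ is the unique kept cell within distance $r$ of $y$. These events contribute at most $4g\varepsilon\ln n$. If $y$ lies in the image of a component of type~1 or~3, we gain an additional factor $2j/n$. So these events contribute at most
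$$
\sum_{T\in\cC}\frac{2|T|}{n}\,8^{-|T|}\omega^*(T)\leq\varepsilon.
$$
All of these bounds are $o(1)$.
\end{proof}

\section{Remaining challenges}
\label{sc:questions}

We made no attempt to optimise the constant in Theorem~\ref{th:degenerate}. It would be interesting to know its correct dependence on $\Delta$. One may also ask whether the universality threshold is asymptotically equal to the largest threshold of a single member of $\cD(n,d,\Delta)$.

Theorem~\ref{th:fragmentation} makes no assumption on density. In contrast, Claim~\ref{cl:seed} uses that $d$ is an integer, so that only the two smallest values of the deficiency have to be controlled. We expect that this restriction can be removed.

\begin{conjecture}
For all $\Delta$ and $\delta>0$ there is $C>0$ such that, for every $q=q(n)\leq 1/C$, whp $G(n,Cq)$ contains all $n$-vertex graphs $H$ with maximum degree at most $\Delta$ that satisfy $n^{|V(F)|}q^{|E(F)|}\geq n^{1+\delta}$ for every $F\subset H$ with at least one edge.
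\end{conjecture}

Triangle factors show that $\delta$ cannot be replaced by $0$.

\end{document}
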